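# The Ramsey number of a sparse graph of small bandwidth is at most (χ + o(1))n

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $n$-vertex graph $H$ of bounded degree and bandwidth $o(n)$ has Ramsey number at most $(\chi(H)+o(1))n$. This settles a problem of Allen, Brightwell and Skokan, with the best possible constant. We also show that, for every $k\ge2$, the $k$th powers of the path and of the cycle on $n$ vertices have Ramsey number $(k+1+o(1))n$. The main bound extends to arrangeable and to degenerate graphs of small bandwidth. For planar graphs of bounded degree it improves $12n$ to the optimal $(4+o(1))n$.

## 1. Introduction

The Ramsey number $R(G,H)$ is the least $N$ such that every red–blue colouring of the edges of $K_N$ contains a red $G$ or a blue $H$. Write $R(H)=R(H,H)$. A vertex ordering has *bandwidth* at most $b$ if adjacent vertices are at most $b$ positions apart. The bandwidth of a graph is the least bandwidth of an ordering. We write $P_n^k$ and $C_n^k$ for the $k$th powers of the path and the cycle.

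### Previous results

Burr conjectured that large connected graphs of bounded degree attain the natural lower bound for $R(H)$, which is at most $\chi(H)|H|$. Graham, Rödl and Ruciński [8] disproved this using expanders: bipartite graphs of maximum degree $\Delta$ can have $R(H)\ge 2^{c\Delta}|H|$.

Allen, Brightwell and Skokan [1] showed that small bandwidth rescues the conjecture up to a factor of about two. For $n$-vertex graphs of bounded degree and bandwidth $o(n)$ they proved
$$R(H)\le(2\chi(H)+4)n.$$
They proposed that the bound should be $(\chi(H)+C)n$, and named $H=P_n^k$ as the first case to settle. For $k\ge2$ and $(k+1)\mid n$ they proved
$$(k+1)n-2k\le R(P_n^k)\le\Big(2k+2+\frac2{k+1}+o(1)\Big)n,$$
and they suspected that the lower bound is tight. The subsequent progress is as follows.

- Mota, Sárközy, Schacht and Taraz [13] settled the bipartite case asymptotically.
- Allen, Mergoni Cecchelli, Roberts and Skokan [2] determined $R(P_n^2)$ and $R(C_{3t}^2)$ exactly for large orders. They also proved $R(H)\le(9+o(1))t$ when $H$ has bounded degree, sublinear bandwidth and a proper 3-colouring with classes of size at most $t$.
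- Böttcher, Taraz and Würfl [6] extended the bound $12n$ from bounded-degree planar graphs to almost all planar graphs.
- Lee [10] proved $R(H)\le(2\chi(H)+5)n$ for graphs of bounded degeneracy and bandwidth at most $n^{1-\delta}$, and predicted that the factor two can be removed.

To our knowledge, the general bound of [1] has not been improved for any $\chi\ge4$, and the asymptotic value of $R(P_n^k)$ was not known for any $k\ge3$.

### New results

A graph is *$p$-degenerate* if it has an ordering in which every vertex has at most $p$ earlier neighbours. It is *$p$-arrangeable* [7] if it has an ordering $x_1,\dots,x_n$ such that, for each $i$, the later neighbours of $x_i$ together have at most $p$ neighbours in $\{x_1,\dots,x_i\}$. Graphs of maximum degree $\Delta$ are $\Delta^2$-arrangeable. In a $p$-arrangeable ordering, every vertex has at most $p$ earlier neighbours.

**Theorem 1.** For all $p\in\mathbb N$ and $\gamma,\delta\in(0,1)$ there are $\beta>0$ and $n_0$ such that the following holds. Let $H$ be a graph on $n\ge n_0$ vertices that is either

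1. $p$-arrangeable with bandwidth at most $\beta n$, or
2. $p$-degenerate with bandwidth at most $n^{1-\delta}$.

Then $R(H)\le(\chi(H)+\gamma)n$.

**Theorem 2.** For every fixed $k\ge2$, both $R(P_n^k)$ and $R(C_n^k)$ equal $(k+1+o(1))n$. Moreover, if $(k+1)\mid n$, then
$$R(P_n^k)\ge(k+1)n-2k-1+R\big(K_{\lfloor k/2\rfloor+1},K_{\lceil k/2\rceil+1}\big).\tag{1}$$

Thus the constant in Theorem 1 is optimal for every $\chi\ge3$. The lower bound of [1] is asymptotically correct, but by (1) it falls short of the truth by an additive term at least exponential in $k$. The result for cycles needs no divisibility condition, even though $\chi(C_n^k)=k+2$ for large $n$ not divisible by $k+1$.

**Corollary 3.** For every $\gamma>0$ there is $c>0$ such that every large $n$-vertex planar graph $H$ with $\Delta(H)\le n^c$ has $R(H)\le(4+\gamma)n$.

Indeed, planar graphs are 4-colourable and 10-arrangeable [9], and those of maximum degree at most $\Delta$ have bandwidth at most $15n/\log_\Delta n$ [4]. The constant 4 is optimal because $P_n^3$ is planar. The corollary covers almost all planar graphs, since these have maximum degree $O(\log n)$ [12].

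All the upper bounds follow from one off-diagonal statement. Given $p,\delta,\beta$, put $b=\lfloor\beta t\rfloor$. Call a graph *$(r,t)$-admissible* if it has at most $rt$ vertices and an ordering of bandwidth at most $b$ such that:

- there is a proper colouring with colours $1,\dots,r+1$ in which colour $r+1$ occurs only among the first $b$ vertices;
- either the graph is $p$-arrangeable, or it is $p$-degenerate and this ordering has bandwidth at most $t^{1-\delta}$.

**Theorem 4.** For all $r,s\ge2$, $p\in\mathbb N$ and $\gamma,\delta\in(0,1)$ there is $\beta>0$ such that the following holds for all large integers $t$. If $G$ is $(r,t)$-admissible and $H$ is $(s,t)$-admissible, then $R(G,H)\le(1+\gamma)rst$.

### Method

We start from the idea behind the bandwidth theorem of Staden and Treglown [14] for locally dense graphs. If cliques larger than $\chi(H)$ are available throughout the host, they can be used both to connect parts of the embedding and to balance the colour classes of $H$.

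A 2-coloured complete graph need not be locally dense in either colour. However, almost all of it can be cut into boundedly many blocks, each a regular blow-up of an oversized monochromatic clique. We record the colour of each block as a *loop* in the reduced graph. Between vertices with red loops, ordinary red connectivity then gives the clique connectivity needed for embedding. This reduces the problem to a weighted statement about graphs with loops, in the spirit of Łuczak's connected matchings [11].

Partitions into large monochromatic cliques were also used in [1, 2]. The factor two in [1] comes from discarding the cliques of the minority colour, while [2] analyses both colours in the case of triangles. Our main new step is Lemma 5, which handles both colours for all clique sizes.

## 2. Coloured graphs with loops

A *pattern* is a finite set $V$ with weights $\mu:V\to(0,\infty)$ and a partial red–blue colouring of the unordered pairs $uv$, where $u=v$ is allowed. Every loop $vv$ is coloured, and we call $v$ red or blue accordingly. The pattern is *complete* if all pairs are coloured. Weights of sets are defined by summation.

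A *red $r$-clique* is a multiset $K=\{v_1,\dots,v_r\}$ such that $v_iv_j$ is red for all $i\ne j$. Thus only red vertices can be repeated. Let $m_K(v)$ be the multiplicity of $v$ in $K$.

Two red $r$-cliques are adjacent if one arises from the other by replacing one element. The connected classes of this relation are the *red $r$-components*. Such a component is

- *flexible* if one of its cliques extends to a red $(r+1)$-clique;
- *heavy* if there is a random clique $K$, taking values in the component, with $\mathbb E\,m_K(v)\le\mu(v)$ for all $v$;
- *good* if it is flexible and heavy.

The same definitions apply to blue.

We use the following standard fact.

**Rounding.** Let $X_1,\dots,X_\ell$ be disjoint finite sets with nonnegative weights $w$. Suppose that $w(X_i)\le1$ for all $i$, and let $\sigma$ be the total weight. Then there is a random set $S$ that meets each $X_i$ at most once, has size $\lfloor\sigma\rfloor$ or $\lceil\sigma\rceil$, and contains each $u$ with probability $w(u)$.

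To see this, partition $[0,\sigma)$ into half-open intervals of lengths $w(u)$, keeping those from each $X_i$ consecutive. Take the elements whose intervals meet $\theta+\mathbb Z$, where $\theta$ is uniform in $[0,1)$.

**Lemma 5.** Let $r,s\ge2$. Every complete pattern with $\mu(V)>rs$ has a good red $r$-component or a good blue $s$-component.

*Proof.* Suppose not. A *red part* is the vertex set of a connected component of the red graph induced on the red vertices. Define *blue parts* symmetrically. All pairs between distinct red parts are blue, and all pairs between distinct blue parts are red.

Let $A_1,\dots,A_a$ be the red parts of weight at least 1, and let $B_1,\dots,B_b$ be the blue parts of weight at least 1. Denote their unions by $A$ and $B$. Let $C$ be the set of remaining red vertices and $D$ the set of remaining blue vertices. Put $c=\mu(C)$ and $d=\mu(D)$. For $v$ in a part $X$, put
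$$w(v)=\frac{\mu(v)}{\max\{1,\mu(X)\}}.$$
Then $w\le\mu$, and every part has $w$-weight at most 1. The red vertices have total $w$-weight $a+c$, and the blue vertices have total $w$-weight $b+d$.

**Step 1: cliques across parts.** Suppose there are at least $s$ red parts. Any $s$ vertices from distinct red parts form a blue clique. All these cliques lie in one blue $s$-component $M$, because we may replace a vertex by any vertex of the same part or of an unused part.

If $a+c>s$, then there are more than $s$ red parts, so $M$ is flexible. Rounding the weights $sw/(a+c)$ on the red parts shows that $M$ is also heavy, a contradiction. Hence $a+c\le s$, and symmetrically $b+d\le r$.

Put $x=s-a$ and $y=r-b$. These are integers with
$$0\le c\le x,\qquad 0\le d\le y.$$
By symmetry we may assume that $x\le y$.

**Step 2: the weight of a large part.** For $v\in A_i$, let $\sigma(v)$ be the total $w$-weight of the blue vertices joined to $v$ in red. Then $\sigma(v)\le b+d\le r$. We claim that
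$$\mu(A_i)\le r-\sum_{v\in A_i}w(v)\sigma(v).\tag{2}$$

Since $A_i$ is connected in red, the $r$-cliques $\{v,\dots,v\}$ with $v\in A_i$ lie in one red component $T$. This component is flexible, so it is not heavy.

For $v\in A_i$, round $w$ on the blue vertices joined to $v$ in red, grouped by blue part. This gives a random red clique of at most $r$ vertices. Add copies of $v$ to obtain a red $r$-clique $K_v$. Replacing its elements by $v$ one at a time shows that $K_v\in T$, even if no copy of $v$ was added. In $K_v$, each blue vertex $u$ has expected multiplicity at most $\mu(u)$, and $v$ has expected multiplicity $\rho(v):=r-\sigma(v)$.

If some $\rho(v)=0$, then $K_v$ shows that $T$ is heavy. So we may define
$$Z=\sum_{v\in A_i}\frac{\mu(v)}{\rho(v)}.$$
Choose $v$ with probability $\mu(v)/(Z\rho(v))$ and then take $K_v$. Each $v\in A_i$ now has expected multiplicity $\mu(v)/Z$, and the bound for blue vertices still holds. Since $T$ is not heavy, $Z<1$. By Cauchy–Schwarz,
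$$\mu(A_i)^2\le Z\sum_{v\in A_i}\mu(v)\rho(v)\le\sum_{v\in A_i}\mu(v)\rho(v).$$
Dividing by $\mu(A_i)$ proves (2).

**Step 3: adding the two colours.** Let $\operatorname{red}(X,Y)$ be the sum of $w(u)w(v)$ over red pairs with $u\in X$ and $v\in Y$. Define $\operatorname{blue}(X,Y)$ similarly. Summing (2) and its blue counterpart gives
$$\mu(A)\le ar-\operatorname{red}(A,B)-\operatorname{red}(A,D),\qquad \mu(B)\le bs-\operatorname{blue}(A,B).$$
Now $\operatorname{red}(A,B)+\operatorname{blue}(A,B)=ab$ and $ar+bs-ab=rs-xy$. Since $\mu(V)>rs$, it follows that
$$c+d-\operatorname{red}(A,D)>xy.\tag{3}$$

If $x\ge2$, then $c+d\le x+y\le xy$, contradicting (3). So $x\in\{0,1\}$. Also $c\le x\le xy$, so $d>0$.

Independently choose $v_i\in A_i$ with distribution $w$ for each $i$, and $u\in D$ with distribution $\mu/d$. Let $E$ be the event that all pairs $uv_i$ are blue, and let $P$ be its probability. The union bound gives $P\ge1-\operatorname{red}(A,D)/d$. Hence
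$$c+dP>xy.\tag{4}$$

*Case $x=0$.* Here $a=s$, $c=0$ and $P>0$. The random clique $\{v_1,\dots,v_s\}$ shows that $M$ is heavy. When $E$ occurs, this clique extends by $u$, so $M$ is flexible. This is a contradiction.

*Case $x=1$.* Here $a=s-1$. Since $c,d\le y$, inequality (4) gives $c>0$ and $P>0$. In particular, $M$ is defined.

Put $\lambda=\min\{1,d\}$. Then $c+\lambda P>1$. For $d\le1$ this is immediate from (4). For $d>1$ it follows from $d(c+P)\ge c+dP>y\ge d$.

Complete $\{v_1,\dots,v_{s-1}\}$ to a random blue $s$-clique $K$ as follows. If $E$ occurs and an independent coin of success probability $\lambda$ succeeds, add $u$. Otherwise add a vertex of $C$ with distribution $\mu/c$. Always $K\in M$, since $u$ can be replaced by a vertex of $C$.

The probability that a vertex $v$ lies in $K$ is at most
$$w(v)\ \ (v\in A),\qquad \frac{\lambda\mu(v)}d\ \ (v\in D),\qquad \frac{(1-\lambda P)\mu(v)}c\ \ (v\in C).$$
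Each of these is at most $\mu(v)$, so $M$ is heavy. When $E$ occurs, $\{v_1,\dots,v_{s-1},u,u\}$ is a blue $(s+1)$-clique, so $M$ is flexible. This is again a contradiction. ∎

Next we allow a few uncoloured pairs.

**Lemma 6.** For $r,s\ge2$ and $\gamma>0$ there is $\xi>0$ such that the conclusion of Lemma 5 holds for every pattern with
$$\mu(V)\ge(1+\gamma)rs\quad\text{and}\quad\sum_{(u,v)\text{ uncoloured}}\mu(u)\mu(v)\le\xi\mu(V)^2.$$

*Proof.* Suppose that no flexible red $r$-component or blue $s$-component is heavy. By linear programming duality, each flexible component $T$ has a function $h_T:V\to[0,\infty)$ with
$$\sum_v m_K(v)h_T(v)\ge1\quad(K\in T),\qquad \sum_v\mu(v)h_T(v)<1.$$
Truncating, we may assume that $h_T\le1$.

Sample $v_1,\dots,v_m$ independently with distribution $\mu/\mu(V)$, and put $\lambda=(1+\gamma/2)rs$. We claim that some outcome has both of the following properties.

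- (a) Every pair $v_iv_j$ is coloured.
- (b) For every flexible component $T$ containing a clique made of sampled vertices, $\frac\lambda m\sum_i h_T(v_i)<1$.

For (b), fix an $r$-tuple or an $s$-tuple of indices and condition on the corresponding vertices. If they form a clique in a flexible component, they determine $T$. The remaining values $h_T(v_i)$ are independent, lie in $[0,1]$ and have mean less than $1/((1+\gamma)rs)$. By Hoeffding's inequality and the union bound, for large $m$ property (b) fails with probability at most $(m^r+m^s)e^{-\kappa m}$, where $\kappa=\kappa(r,s,\gamma)>0$.

Fix $m$ so that this probability is less than $1/2$, and put $\xi=1/(2m^2)$. Then (a) fails with probability at most $1/2$. This proves the claim.

Define a complete pattern on $[m]$ by giving each index weight $\lambda/m$ and giving $ij$ the colour of $v_iv_j$. By Lemma 5 it has a good component. The map $i\mapsto v_i$ sends this component into a single flexible component $T$ of the original pattern. If $K$ witnesses heaviness in the sampled pattern, then
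$$1\le\mathbb E\sum_i m_K(i)h_T(v_i)\le\frac\lambda m\sum_i h_T(v_i)<1,$$
a contradiction. ∎

## 3. From a colouring to a pattern

A pair $(X,Y)$ of disjoint vertex sets is *$\varepsilon$-regular* if, whenever $X'\subseteq X$ and $Y'\subseteq Y$ satisfy $|X'|\ge\varepsilon|X|$ and $|Y'|\ge\varepsilon|Y|$, the densities of $(X',Y')$ and $(X,Y)$ differ by at most $\varepsilon$. In a 2-coloured complete graph, regularity in red is equivalent to regularity in blue.

We use Szemerédi's regularity lemma in the following form. For every $\varepsilon>0$ there is $M(\varepsilon)$ such that, after discarding at most an $\varepsilon$-fraction of its vertices, every large graph can be split into $\ell$ equal parts, where $1/\varepsilon\le\ell\le M(\varepsilon)$ and all but at most $\varepsilon\ell^2$ pairs of parts are $\varepsilon$-regular.

**Lemma 7.** For $q\ge2$ and $\varepsilon,\xi>0$ there is $L$ such that the following holds for large $N$. For every red–blue colouring of $K_N$ there are disjoint vertex sets $U_{v,i}$ ($v\in V$, $i\in[q]$) and a partial colouring of the pairs of $V$, including all loops, with these properties.

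1. $|U_{v,1}|=\dots=|U_{v,q}|=:n_v\ge N/L$, and $\sum_v qn_v\ge(1-\xi)N$.
2. If $uv$ is coloured and $(u,i)\ne(v,j)$, then $(U_{u,i},U_{v,j})$ is $\varepsilon$-regular with density at least $1/3$ in that colour.
3. $\sum_{(u,v)\text{ uncoloured}}q^2n_un_v\le\xi N^2$.

*Proof.* Choose $\varepsilon_1$ sufficiently small in terms of $\varepsilon,\xi,q$. Then choose $\varepsilon_0$ sufficiently small in terms of $\varepsilon_1$ and $M(\varepsilon_1)$. Apply the regularity lemma with $\varepsilon_0$ to the red graph. Apply it again with $\varepsilon_1$ inside each resulting part $W$, obtaining $\ell_W$ *cells*.

Among any $\xi\ell_W/2$ or more cells of $W$, the proportion of irregular pairs is $O(\varepsilon_1/\xi^2)$. By Turán's theorem, some $4^q$ of these cells are pairwise $\varepsilon_1$-regular. By Ramsey's theorem, $q$ of those have the same majority colour on all their pairs. Call these $q$ cells a *block* $v$, label them $U_{v,1},\dots,U_{v,q}$, and give the loop $vv$ that colour. Remove the block and repeat until fewer than $\xi\ell_W/2$ cells remain. At most $(\varepsilon_0+\varepsilon_1+\xi/2)N$ vertices are lost in total, so property 1 holds for a suitable $L$.

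If blocks $u$ and $v$ lie in distinct parts $W,W'$ that form an $\varepsilon_0$-regular pair, give $uv$ the majority colour of $(W,W')$. Every cell occupies at least a $1/(2M(\varepsilon_1))$-fraction of its part. Hence the corresponding pairs of cells are $\varepsilon$-regular with density at least $1/2-\varepsilon_0$ in that colour. This proves property 2.

The uncoloured pairs lie inside one part or across an irregular pair of parts. They contribute at most $3\varepsilon_0N^2$ to the sum in property 3. ∎

## 4. From a good component to a homomorphism

Given a pattern and an integer $q>r$, let $F$ be the simple graph on $V\times[q]$ in which distinct vertices $(u,i)$ and $(v,j)$ are adjacent when $uv$ is red. The next lemma uses an oversized clique to redistribute colour classes, as in the lemmas for $H$ in [5, 14].

**Lemma 8.** For $q>r\ge2$, $L\in\mathbb N$ and $\alpha>0$ there is $\beta_0>0$ such that the following holds. Suppose that a pattern with $q|V|\le L$ has a good red $r$-component $T$. Let $G$ have $rt$ vertices and an ordering of bandwidth at most $b$, where $1\le b\le\beta_0t$. Suppose that $G$ has a proper $(r+1)$-colouring in which colour $r+1$ occurs only among the first $b$ vertices.

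Then there is a homomorphism $\phi:G\to F$ such that
$$|\phi^{-1}(v,i)|\le(\mu(v)/q+\alpha)t\quad\text{for all }(v,i),$$
and any $2b+1$ consecutive vertices have at most $4r$ distinct images.

*Proof.* A *lift* of $K\in T$ is an ordered $r$-tuple of distinct vertices of $F$ whose projections to $V$ form the multiset $K$. Every lift spans a clique in $F$. A *move* passes from one lift of a clique in $T$ to another by changing one entry.

We first show that any two lifts are connected by moves. Two lifts of the same clique are connected up to order, by repeatedly replacing an entry $(v,i)$ with an unused $(v,j)$. If $K$ and $K'$ are adjacent, one move turns any lift of $K$ into a lift of $K'$.

By flexibility and $q\ge r+1$, some lift $z^0$ extends by a vertex $z^*$ to an $(r+1)$-clique of $F$. Any two entries of $z^0$, or of a reordering of it, can be exchanged by the moves
$$(z,z')\to(z^*,z')\to(z^*,z)\to(z',z).$$
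Hence all lifts are connected. A shortest connecting sequence has at most $L^r$ terms.

Split the ordering of $G$ into $m$ consecutive segments $J_1,\dots,J_m$ of nearly equal size, where $m$ is large in terms of $r,L,\alpha$. Independently for each $h\in[m]$, choose a clique from the distribution witnessing that $T$ is heavy, and then a uniformly random lift $z^h$ of it. By symmetry, each entry of $z^h$ equals $(v,i)$ with probability at most $\mu(v)/(rq)$.

Provisionally send the vertices of colour $j\le r$ in $J_h$ to the entry $z^h_j$. The number sent to $(v,i)$ has mean at most $\mu(v)t/q$ and variance at most $m(2rt/m)^2$. By Chebyshev's inequality, we can fix the lifts so that this number is at most $(\mu(v)/q+\alpha/2)t$ for every $(v,i)$.

Now cut off $L^r+1$ intervals of length $b$ from the start of each $J_h$. Assign lifts to them so that the first two receive $z^{h-1}$, the last receives $z^h$, and consecutive lifts differ in at most one entry. The rest of $J_h$ forms one interval and receives $z^h$. For small $\beta_0$ it also has length at least $b$.

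Let $\phi$ send a vertex of colour $j\le r$ to the $j$th entry of the lift of its interval. Send the vertices of colour $r+1$ to $z^*$. This differs from the provisional assignment on at most $m(L^r+1)b\le\alpha t/2$ vertices, which gives the required bound on the preimages.

Every edge of $G$ lies within one interval or between two consecutive intervals. Suppose its ends have colours $j\ne j'$, both at most $r$. The two lifts agree in position $j$ or in position $j'$. So the two images are distinct entries of a single lift, and are adjacent. An edge with an end of colour $r+1$ lies in the first two intervals, so its image joins $z^*$ to an entry of $z^0$. Thus $\phi$ is a homomorphism.

Finally, $2b+1$ consecutive vertices meet at most three intervals, so they have at most $3r+1\le4r$ images. ∎

## 5. Two embedding lemmas

Let $\Gamma$ be a graph on $N$ vertices and let $F$ be a simple graph. An *$(\varepsilon,L)$-model* of $F$ in $\Gamma$ consists of disjoint sets $U_z$ ($z\in V(F)$), each of size at least $N/L$, such that $(U_z,U_{z'})$ is $\varepsilon$-regular with density $d_{zz'}\ge1/3$ for every edge $zz'$. For $0<\eta<1$, a homomorphism $\phi:G\to F$ is *$\eta$-fitting* if $|\phi^{-1}(z)|\le(1-\eta)|U_z|$ for all $z$.

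Let $zz'\in E(F)$ and let $Y\subseteq U_{z'}$ have size at least $\varepsilon|U_{z'}|$. A vertex of $U_z$ is *typical* for $Y$ if it has $(d_{zz'}\pm\varepsilon)|Y|$ neighbours in $Y$. All but at most $2\varepsilon|U_z|$ vertices of $U_z$ are typical. We always take $\varepsilon\le1/12$, so a typical vertex has at least $|Y|/4$ neighbours in $Y$.

The first lemma combines the greedy embedding of Chen and Schelp [7] with a small reserve and a second-moment argument, related to the use of weighted regularity in [3]. It is all that is needed for graphs of bounded degree.

**Lemma 9.** For all $p,k,\eta$ there is $\varepsilon>0$ such that for every $L$ there is $\beta_1>0$ with the following property for large $N$. Suppose that $\Gamma$ contains an $(\varepsilon,L)$-model of $F$ and that $\phi:G\to F$ is $\eta$-fitting. If $G$ is $p$-arrangeable, $\Delta(G)\le\beta_1N$, and $|\phi(N_G(x))|\le k$ for all $x$, then $G\subseteq\Gamma$.

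*Proof.* Put $X_z=\phi^{-1}(z)$ and $\theta=\eta4^{-p}/6$. Take $\varepsilon$ sufficiently small in terms of $p,k,\eta$. Fix a reserve $S_z\subseteq U_z$ of size $\lfloor\eta|U_z|/2\rfloor$.

We embed the vertices in a $p$-arrangeable order, sending $X_z$ into $U_z$. Call the earlier neighbours of a vertex its *parents*, and the later ones its *children*.

For $y\in X_z$, let $C(y)$ be the set of vertices of $U_z$, used or not, that are adjacent to the images of all parents of $y$ embedded so far. Let $\pi(y)\ge3^{-p}$ be the product of the densities $d_{\phi(x)z}$ over these parents $x$. We always choose the image of a vertex to be typical for $C(y)$ and $C(y)\cap S_{\phi(y)}$, for each of its children $y$. By induction on the number of embedded parents, this ensures that
$$|C(y)|=(\pi(y)\pm p\varepsilon)|U_z|,\qquad |C(y)\cap S_z|\ge4^{-p}|S_z|\ge2\theta|U_z|.\tag{5}$$

An ordered pair $(y,y')\in X_z^2$ is *spoilt* from the start if $y=y'$ or if $y$ and $y'$ have a common parent. Any other pair becomes spoilt when a parent of $y$ or $y'$ is sent to a vertex that is not typical for the current set $C(y)\cap C(y')$. A pair that is not spoilt satisfies
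$$|C(y)\cap C(y')|=(\pi(y)\pi(y')\pm2p\varepsilon)|U_z|.\tag{6}$$
All the sets in (5) and (6) are large enough for typicality to be defined.

**Choosing an image.** Call $x\in X_z$ *exceptional* if, when its turn comes, $C(x)\setminus S_z$ has fewer than $\theta|U_z|$ unused vertices. Let $Y$ be the set of unused vertices in $C(x)\cap S_z$ if $x$ is exceptional, and in $C(x)\setminus S_z$ otherwise. As long as $X_z$ has at most $\theta|U_z|$ exceptional vertices, (5) gives $|Y|\ge\theta|U_z|$.

By arrangeability, the children $y$ of $x$ have at most $k2^p$ distinct sets $C(y)$. So the typicality requirements exclude at most $4k2^p\varepsilon|U_z|<|Y|/2$ vertices.

Let $e_{z'}$ be the number of children of $x$ in $X_{z'}$. A uniformly random image in $Y$ spoils, in expectation, at most $(4\varepsilon/\theta)e_{z'}|X_{z'}|$ new pairs in $X_{z'}^2$. At most $k$ of the numbers $e_{z'}$ are nonzero. By Markov's inequality, at least half of the vertices of $Y$ spoil at most $(8k\varepsilon/\theta)e_{z'}|X_{z'}|$ new pairs for every $z'$. Choose such an image that also meets the typicality requirements.

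Throughout the process, the number of spoilt pairs in $X_z^2$ is therefore at most
$$(p\Delta(G)+1)|X_z|+(8kp\varepsilon/\theta)|X_z|^2\le\sqrt\varepsilon\,|U_z|^2,\tag{7}$$
provided that $\beta_1$ is small and $N$ is large.

**Few vertices are exceptional.** Suppose that at some moment the set $Q$ of exceptional vertices in some $X_z$ has size greater than $\theta|U_z|$. Let $W$ be the set of vertices of $U_z\setminus S_z$ unused at the first such moment. Then $|W|\ge\eta|U_z|/2$.

Define $f_y=\pi(y)-\mathbf 1_{C(y)}$ on $U_z$, and take expectations over a uniform vertex of $U_z$. For $y\in Q$ we have $|C(y)\cap W|<\theta|U_z|$, so
$$\mathbb E[f_y\mathbf 1_W]\ge3^{-p}\eta/2-\theta\ge\theta.$$
By (5) and (6), $|\mathbb E[f_yf_{y'}]|\le4p\varepsilon$ for pairs that are not spoilt. For spoilt pairs this quantity is at most 1. Cauchy–Schwarz and (7) give
$$\theta^2|Q|^2\le\mathbb E\Big(\sum_{y\in Q}f_y\Big)^2\le\big(4p\varepsilon+\sqrt\varepsilon/\theta^2\big)|Q|^2.$$
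This is false for small $\varepsilon$. Hence the process embeds all of $G$. ∎

The second lemma is a variant of Lee's iterated dependent random choice [10], which we prove by direct counting.

**Lemma 10.** For all $p,k,\eta,\delta$ there is $\varepsilon>0$ such that the following holds for every $L$ and all large $N$. Suppose that $\Gamma$ contains an $(\varepsilon,L)$-model of $F$ and that $\phi:G\to F$ is $\eta$-fitting. Suppose that $G$ has an ordering, cut into consecutive windows $W_1,\dots,W_\ell$, such that

- every vertex has at most $p$ earlier neighbours;
- every edge lies within a window or between consecutive windows;
- $|W_i|\le w:=N^{1-\delta}$ and $|\phi(W_i)|\le k$ for all $i$.

Then $G\subseteq\Gamma$.

*Proof.* Put $h=\lceil(p+1)/\delta\rceil$, $\rho=\eta4^{-kh}$ and $\varepsilon=\rho^2/(16k)$. Let $W_i=\emptyset$ for $i\notin[\ell]$. Put $Z_i=\phi(W_i)$ and $e_i=h|Z_i|$. Implied constants below depend only on $p,k,\eta,\delta,L$.

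An *$i$-frame* is a family $T=(T_z)_{z\in Z_i}$ of tuples $T_z\in U_z^h$ such that $T_z$ is completely joined to $T_{z'}$ whenever $zz'\in E(F)$. For any $z\in V(F)$, let $N_z(T)$ be the set of vertices of $U_z$ adjacent to every entry of every $T_{z'}$ with $zz'\in E(F)$. An $(i+1)$-frame $T'$ *extends* $T$ if each $T'_z$ lies in $N_z(T)$. Equivalently, each $T_z$ lies in $N_z(T')$.

We embed the windows in order, sending each $x$ into $U_{\phi(x)}$. Let $Y_i$ be the set of vertices of $\Gamma$ not used by $W_1,\dots,W_{i-2}$. Then $|Y_i\cap U_z|\ge\eta|U_z|$ for all $z$.

**Most frames are safe.** Let $T$ be an $i$-frame inside $Y_i$. An extension $T'$ is *bad* for $T$ if there are $z\in Z_i$ and a set $X$ of at most $p$ vertices, completely joined to $T_z$, with fewer than $2w$ common neighbours in
$$Y_i\cap N_z(T)\cap N_z(T').$$

Fix $z$, $X$, $T'$ and all tuples of $T$ other than $T_z$. This determines the set of common neighbours in question, and that set contains every entry of $T_z$. So at most $(2w)^h$ choices of $T_z$ give a pair that is bad because of $z$ and $X$. The number of bad pairs $(T,T')$ is therefore at most
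$$k(N+1)^pN^{e_i+e_{i+1}-h}(2w)^h=O(N^{e_i+e_{i+1}-1}).$$
Call $T$ *safe* if it has at most $N^{e_{i+1}-1/2}$ bad extensions. All but $O(N^{e_i-1/2})$ of the $i$-frames inside $Y_i$ are safe.

**The induction.** At the start of step $i$, where $0\le i\le\ell$, we require that:

- $W_1,\dots,W_{i-1}$ have been embedded;
- we have a safe $i$-frame $T^i$ inside $Y_i$, with $|N_z(T^i)\cap Y_i|\ge\rho|U_z|$ for all $z\in Z_{i+1}$;
- each $x\in W_{i-1}$ has its image in $N_{\phi(x)}(T^i)$.

For $i=0$ the empty frame suffices. At the start of step $i$, the set $Y_{i+1}$ is already determined.

Choose the entries of $T^{i+1}$ one at a time, keeping track of at most $2k$ sets. Initially these are
$$P_z=N_z(T^i)\cap Y_{i+1}\quad(z\in Z_{i+1}),\qquad P'_z=U_z\cap Y_{i+1}\quad(z\in Z_{i+2}),$$
of sizes at least $\rho|U_z|/2$ and $\eta|U_z|$ respectively. Choose each entry of $T^{i+1}_z$ from the current $P_z$, typical for every tracked set whose index is adjacent to $z$ in $F$. Then intersect those sets with its neighbourhood.

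Each tracked set keeps at least a $4^{-kh}$-fraction of its initial size. Hence each entry has at least $(\rho^2/2-4k\varepsilon)|U_z|=\rho^2|U_z|/4$ choices. At the end, $P'_z=N_z(T^{i+1})\cap Y_{i+1}$ has size at least $\rho|U_z|$.

This gives $\Omega(N^{e_{i+1}})$ extensions of $T^i$ inside $Y_{i+1}$ with the required sizes. Only $O(N^{e_{i+1}-1/2})$ of them are unsafe or bad for $T^i$. Fix one that is neither.

Now embed $W_i$ in order, sending a vertex $x$ with $\phi(x)=z$ into $Y_i\cap N_z(T^i)\cap N_z(T^{i+1})$. Each earlier neighbour $x'$ of $x$ has its image in $N_{\phi(x')}(T^i)$, so that image is completely joined to $T^i_z$. Since $T^{i+1}$ is not bad, these images have at least $2w$ common neighbours in the target set. Fewer than $2w$ vertices of $Y_i$ have been used, so $x$ can be embedded. This completes step $i$. ∎

## 6. Proofs of the upper bounds

*Proof of Theorem 4.* Add isolated vertices at the ends of the orderings so that $|G|=rt$ and $|H|=st$. Choose constants in the following order.

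1. Put $q=\max\{r,s\}+1$ and $\eta=\gamma/10$.
2. Choose $0<\xi\le\gamma/10$ so that $2\xi$ is small enough for Lemma 6 with $\gamma/2$.
3. Choose $\varepsilon$ small enough for Lemma 9 with parameters $p,4q,\eta/2$ and for Lemma 10 with parameters $4p,4q,\eta/2,\delta/2$.
4. Take $L$ from Lemma 7, and put $\alpha=\eta/(2L)$.
5. Choose $\beta$ smaller than $\beta_1$ from Lemma 9, and smaller than $\beta_0$ from Lemma 8 for both $r$ and $s$.

Let $N=\lfloor(1+\gamma)rst\rfloor$ and consider any red–blue colouring of $K_N$. Apply Lemma 7, and note that $q|V|\le L$. Give each $v\in V$ the weight
$$\mu(v)=(1-\eta)qn_v/t.$$
For large $t$,
$$\mu(V)\ge(1-\eta)(1-\xi)N/t\ge(1+\gamma/2)rs.$$
The uncoloured pairs have total weight at most $\xi(1-\xi)^{-2}\mu(V)^2\le2\xi\mu(V)^2$. By Lemma 6 and symmetry, we may assume that there is a good red $r$-component.

The sets $U_{v,i}$ form an $(\varepsilon,L)$-model, in the red graph, of the graph $F$ from Section 4. Lemma 8 with $b=\lfloor\beta t\rfloor$ gives a homomorphism $\phi:G\to F$ with
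$$|\phi^{-1}(v,i)|\le(1-\eta)n_v+\alpha t\le(1-\eta/2)n_v.$$
So $\phi$ is $(\eta/2)$-fitting.

Suppose that $G$ is $p$-arrangeable. We have $\Delta(G)\le2b\le\beta_1N$, and each neighbourhood lies among $2b+1$ consecutive vertices. Lemma 9 gives a red copy of $G$.

Otherwise $G$ is $p$-degenerate and its ordering has bandwidth $b_0\le t^{1-\delta}$. We reorder it, in the spirit of [10]. In successive rounds, delete all vertices whose current degree is at most $4p$. Every subgraph has average degree at most $2p$, so each round deletes at least half of the remaining vertices. Thus each vertex $x$ is deleted in some round $\lambda(x)\le1+\log_2(rt)$.

Sort the vertices by increasing value of
$$\operatorname{position}(x)-(b_0+1)\lambda(x).$$
A neighbour $y$ of $x$ with $\lambda(y)<\lambda(x)$ now comes after $x$. So each vertex has at most $4p$ earlier neighbours. Each vertex moves by at most $g=\lceil(b_0+1)(1+\log_2(rt))\rceil$ positions, so the new ordering has bandwidth at most $3g$.

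Cut the new ordering into windows of $3g$ vertices, the last possibly shorter. For large $t$ we have $3g\le N^{1-\delta/2}$. Each window lies among $5g\le2b+1$ consecutive vertices of the old ordering, so it has at most $4r$ images under $\phi$. Lemma 10 gives a red copy of $G$. ∎

*Proof of Theorem 1.* The case $\chi(H)=1$ is trivial. Otherwise $r=\chi(H)$ lies between $2$ and $p+1$. Apply Theorem 4 with $s=r$ and $t=\lceil n/r\rceil$, using $\gamma/(2r)$ and $\delta/2$ in place of $\gamma$ and $\delta$. If the constant $\beta$ in Theorem 1 is small enough and $n$ is large, then $H$ is $(r,t)$-admissible. Hence
$$R(H)\le\Big(1+\frac{\gamma}{2r}\Big)r^2t\le(r+\gamma)n.\qquad∎$$

*Proof of the upper bound in Theorem 2.* Since $P_n^k\subseteq C_n^k$, it suffices to treat cycles. Put $r=k+1$, and let $j$ be the remainder of $n$ modulo $r$. Colour the cycle with $j$ runs $1,2,\dots,r+1$, followed by runs $1,2,\dots,r$. This is a proper colouring of $C_n^k$.

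The ordering $1,n,2,n-1,\dots$ has bandwidth at most $2k$, and colour $r+1$ occurs only in its first $2r(r+1)$ positions. Since $C_n^k$ has bounded degree, it is $(r,\lceil n/r\rceil)$-admissible for large $n$. Theorem 4 gives $R(C_n^k)\le(r+o(1))n$. ∎

## 7. The lower bound

It remains to prove (1). The asymptotic lower bounds for all $n$ then follow by passing to subgraphs. Our construction extends those of [1, 2]; the set $Z$ below replaces the single extra vertex used in [2].

Let $r=k+1$, $n=rt$, $g=\lfloor k/2\rfloor$ and $h=\lceil k/2\rceil$. Take the following disjoint sets:

- red cliques $A_1,\dots,A_k$, each of size $(r-g)t-1$;
- blue cliques $B_1,\dots,B_k$, each of size $(r-h)t-1$;
- a set $C$ of size $t-1$;
- a set $Z$ of size $R(K_{g+1},K_{h+1})-1$, coloured with no red $K_{g+1}$ and no blue $K_{h+1}$.

Colour the other edges as follows.

- Join each $A_i$ in blue to the other $A_j$ and to $C$, and in red to $Z$.
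- Join each $B_i$ in red to the other $B_j$ and to $C$, and in blue to $Z$.
- Join $A_i$ to $B_j$ in red if $j-i\in\{1,\dots,g\}$ modulo $k$, and in blue otherwise.
- Colour the remaining edges arbitrarily.

Each $A_i$ is red to $g$ of the sets $B_j$, and each $B_j$ is blue to $h$ of the sets $A_i$. The number of vertices is
$$r^2t-2k-2+R(K_{g+1},K_{h+1}).$$

Suppose there is a red $P_{rt}^k$. A red $r$-clique meeting $A_i$ has at most $g$ vertices outside $A_i$, because those vertices lie either all in $Z$ or in distinct sets $B_j$ that are red to $A_i$. So it has at least $r-g\ge2$ vertices in $A_i$.

Consecutive $r$-cliques along the path differ in one vertex. Therefore, if the path meets $A_i$, all of these cliques do. Taking $t$ disjoint ones gives $|A_i|\ge(r-g)t$, which is false.

So the path avoids every $A_i$. A red clique in $Z\cup B_1\cup\dots\cup B_k$ has at most $k$ vertices, so every $r$-clique of the path meets $C$. This gives $|C|\ge t$, which is also false.

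The argument for blue is symmetric, using $r-h\ge2$. This proves (1) and completes the proof of Theorem 2. ∎

**Remark.** When $(k+1)\nmid n$, one might expect a lower bound near $(k+2)n$ for $R(C_n^k)$. The natural attempt takes $t=\lfloor n/(k+1)\rfloor$ and uses $k+1$ sets $A_i$ of size about $kt$ and $k+1$ sets $B_j$ of size about $2t$, with $A_i$ red to $B_j$ only for $i=j$. This fails, as Theorem 2 says it must. The sets $B_1,A_2,\dots,A_{k+1}$ span a complete blue $(k+1)$-partite graph in which one part is a blue clique, and this contains $C_n^k$ for large $n$.
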